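\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}

\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Question}[Thm]{Question}

\numberwithin{equation}{section}

\newcommand{\Ml}{M_{\mathrm{loc}}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\bO}{\mathbf{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\sd}{\mathbin{\triangle}}

\begin{document}

\title{The heights of local multiplier towers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a $C^*$-algebra $A$, let $\tau(A)$ be the number of steps, possibly
transfinite, after which the tower
$A \subseteq \Ml(A) \subseteq \Ml(\Ml(A)) \subseteq \cdots$
of local multiplier algebras becomes constant. We prove that \\
(a) every ordinal is equal to $\tau(A)$ for some unital prime
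$C^*$-algebra $A$; and \\
(b) there is a primitive $C^*$-algebra $A$ with a derivation which no element
of $\Ml(A)$ implements, and for which $\Ml(A)$ has an outer derivation. \\
The algebras are nonseparable and are constructed in $ZFC$.
\end{abstract}

\maketitle

\section{Introduction} \label{S:intro}
Let $A$ be a $C^*$-algebra. By an ideal of $A$, we will always mean a closed
two-sided ideal. If $J \subseteq L$ are essential ideals of $A$, then every
multiplier of $L$ restricts to a multiplier of $J$, and this gives an embedding
$M(L) \to M(J)$. The $C^*$-inductive limit of these algebras is the
{\em local multiplier algebra\/} $\Ml(A)$, which was introduced by Elliott
\cite{e} and Pedersen \cite{p}. The standard reference is Ara and Mathieu
\cite{am0}. Since $A \subseteq M(A) \subseteq \Ml(A)$, the construction can be
repeated.

\begin{Def} \label{D:tower}
The {\em local multiplier tower\/} of $A$ is given by the following recursion.
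\begin{enumerate}
\item[(a)] $A_0 = A$.
\item[(b)] $A_{\alpha+1} = \Ml(A_\alpha)$.
\item[(c)] At a limit ordinal $\delta$, the algebra $A_\delta$ is the completion
of $\bigcup_{\alpha<\delta} A_\alpha$.
\end{enumerate}
\end{Def}

By a theorem of Frank and Paulsen \cite{fp}, all of these algebras lie inside the
injective envelope of $A$. Consequently the tower is eventually constant.

\begin{Def} \label{D:height}
The {\em height\/} $\tau(A)$ of the local multiplier tower is the first ordinal
$\alpha$ for which $A_{\alpha+1} = A_\alpha$.
\end{Def}

In 1978, Pedersen \cite{p} proved that every derivation of a separable
$C^*$-algebra $A$ is implemented by an element of $\Ml(A)$. This led him to ask
whether $\tau(A) \leq 1$ always holds, and whether the derivations of $\Ml(A)$
itself are inner. Somerset \cite{s} showed that both answers are positive when
$A$ is unital and separable and its primitive spectrum contains a dense
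$G_\delta$ set of closed points. The first algebra with $\tau(A) > 1$ was an AF
algebra constructed by Ara and Mathieu \cite{am1} in 2006. Argerami, Farenick and
Massey \cite{afm} then showed that $C[0,1] \otimes \mathcal{K}$ is another
example, and many more were found in \cite{am2}. However, to the best of our
knowledge, no tower has been shown to grow at its third step. Thus the following
problem, which is discussed in \cite{am2} and \cite{m}, has remained open.

\begin{Question} \label{Q:tower}
Is there a $C^*$-algebra $A$ with $A_3 \neq A_2$? Must the local multiplier tower
become constant after finitely many steps?
\end{Question}

Pedersen's problem on derivations has also remained open, as has the problem of
removing separability from his theorem. (See \cite{am0}, and also Gogi\'{c}
\cite{g}, where separability is removed for subhomogeneous algebras.)

\begin{Question} \label{Q:der}
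Let $A$ be an arbitrary $C^*$-algebra. Is every derivation of $A$ implemented by
an element of $\Ml(A)$? Is every derivation of $\Ml(A)$ inner?
\end{Question}

We will answer both questions. For the first, it turns out that the height is
subject to no restriction at all.

\begin{Thm} \label{T:main}
For every ordinal $\alpha$, there is a unital prime $C^*$-algebra $A$ such that
$\tau(A) = \alpha$.
\end{Thm}

\begin{Thm} \label{T:der}
There is a primitive $C^*$-algebra $A$ of density character $\aleph_1$ such that
\begin{enumerate}
\item[(a)] some derivation of $A$ is not implemented by any element of $\Ml(A)$;
and
\item[(b)] $\Ml(A)$ has an outer derivation.
\end{enumerate}
\end{Thm}

Pedersen's theorem shows that the density character in Theorem \ref{T:der}(a)
cannot be lowered. The algebras in Theorem \ref{T:main} are also nonseparable,
and both of our proofs depend on this. In particular, we do not settle the
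following problem.

\begin{Question} \label{Q:sep}
Is there a separable $C^*$-algebra $A$ such that $\tau(A) > 2$, or such that
$\Ml(A)$ has an outer derivation?
\end{Question}

The plan of the proof of Theorem \ref{T:main} comes from the work of Hamkins and
Thomas \cite{ht} on automorphism towers of groups. They use the normaliser tower
technique of Thomas \cite{t}. A subgroup $H$ of the automorphism group of a field
$K$ is attached to the large fixed group $PGL(2,K)$. The automorphism tower of
$PGL(2,K) \rtimes H$ then stays inside $P\varGamma L(2,K)$, and its only effect is
to replace $H$ by successive normalisers \cite[Lemma 2.4]{ht}. The required
heights are obtained by placing side by side components which have known heights
and cannot interact. We will do the same for $C^*$-algebras. (We will not need
the forcing by which \cite{ht} subsequently alters the heights.) A crossed product
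$R$ will take the place of $P\varGamma L(2,K)$, and the following operation will
take the place of the normaliser.

\begin{Def} \label{D:derived}
A set $\cS$ of finite sets is a {\em hereditary family\/} if it is closed under
taking subsets. Its {\em derivative\/} is the hereditary family
\[
\cS' = \{ s \in \cS \mid s \text{ is contained in members of } \cS
\text{ of arbitrarily large size} \}.
\]
We set $\cS^{(0)} = \cS$ and $\cS^{(\beta+1)} = (\cS^{(\beta)})'$, and we take
intersections at limit ordinals.
\end{Def}

In Section \ref{S:families}, a short combinatorial argument will reduce Theorem
\ref{T:main} to the next result.

\begin{Thm} \label{T:code}
Let $( \cS_i \mid i \in I )$ be hereditary families. Then there are a unital prime
$C^*$-algebra $A$ and a $C^*$-algebra $R \supseteq A$ with the following
properties.
\begin{enumerate}
\item[(a)] $\Ml(R) = R$.
\item[(b)] The local multiplier tower of $A$ is a chain of subalgebras of $R$.
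\item[(c)] For each ordinal $\beta$, we have $A_\beta = R$ if and only if
$\cS_i^{(\beta)} = \emptyset$ for all $i \in I$.
\end{enumerate}
\end{Thm}

The proof of Theorem \ref{T:code} occupies Section \ref{S:ideal}. Theorem
\ref{T:der} is proved in Section \ref{S:der}, which uses nothing from the earlier
sections except Proposition \ref{P:ideal}.

Our notation for $C^*$-algebras is standard. We write $C_b(Y)$ for the algebra of
bounded continuous complex functions on a space $Y$, and $1_V$ for the
characteristic function of a set $V$. The canonical basis of $\ell^2(X)$ is
$(\delta_x \mid x \in X)$. If $A \subseteq B(H)$, then $A$ is said to be
{\em nondegenerate\/} if $AH$ spans a dense subspace of $H$. All groups are
discrete, and $\sd$ denotes symmetric difference.

\section{Derived families} \label{S:families}
In this section, we assume Theorem \ref{T:code} and deduce Theorem \ref{T:main}.
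We need hereditary families which vanish at prescribed stages. They are variants
of the Schreier families of Alspach and Argyros \cite{aa}. As in
\cite[Definition 2.9]{ht}, each one is assembled from disjoint copies of its
predecessors.

If $\cS$ is a hereditary family and $w$ is a finite set disjoint from
$\bigcup \cS$, let
\[
w * \cS = \{ v \cup s \mid v \subseteq w, \ s \in \cS \}.
\]
The set $v \cup s$ has arbitrarily large supersets in $w * \cS$ exactly when $s$
has arbitrarily large supersets in $\cS$. Hence, by induction on $\delta$,
\begin{equation} \label{E:star}
(w * \cS)^{(\delta)} = w * \cS^{(\delta)}.
\end{equation}

\begin{Def} \label{D:families}
The hereditary families $\cS_\beta$ are defined by recursion on $\beta$.
\begin{enumerate}
\item[(a)] $\cS_0 = \{ \emptyset \}$.
\item[(b)] Let $\beta > 0$. For each $\gamma < \beta$ and $n < \omega$, choose a
copy $\cS_{\gamma,n}$ of $\cS_\gamma$ and a set $w_{\gamma,n}$ of size $n$, in such
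a way that all of the sets $\bigcup \cS_{\gamma,n}$ and $w_{\gamma,n}$ are pairwise
disjoint. Put $\cT_{\gamma,n} = w_{\gamma,n} * \cS_{\gamma,n}$ and
\[
\cS_\beta = \bigcup_{\gamma<\beta} \ \bigcup_{n<\omega} \cT_{\gamma,n}.
\]
\end{enumerate}
\end{Def}

\begin{Lem} \label{L:families}
For every ordinal $\beta$, we have $\cS_\beta^{(\beta)} = \{ \emptyset \}$ and
$\cS_\beta^{(\beta+1)} = \emptyset$.
\end{Lem}

\begin{proof}
The second equation follows from the first, which we prove by induction. It is
clear for $\beta = 0$, so let $\beta > 0$. If $u \in \cT_{\gamma,n}$ is nonempty,
then every member of $\cS_\beta$ which contains $u$ belongs to $\cT_{\gamma,n}$. It
follows by induction on $\delta$ that $u \in \cS_\beta^{(\delta)}$ if and only if
$u \in \cT_{\gamma,n}^{(\delta)}$. By (\ref{E:star}) and the inductive hypothesis,
$\cT_{\gamma,n}^{(\gamma+1)} = \emptyset$. So $\cS_\beta^{(\beta)}$ has no nonempty
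members.

On the other hand, if $\gamma < \beta$, then
$w_{\gamma,n} \in \cT_{\gamma,n}^{(\gamma)} \subseteq \cS_\beta^{(\gamma)}$ for all
$n$. Thus $\emptyset \in \cS_\beta^{(\gamma+1)}$ for every $\gamma < \beta$, and
therefore $\emptyset \in \cS_\beta^{(\beta)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
Apply Theorem \ref{T:code} to $( \cS_\beta \mid \beta < \alpha )$. By Lemma
\ref{L:families}, we have $A_\alpha = R$, while $A_\beta \neq R$ for every
$\beta < \alpha$. Since $\Ml(R) = R$, it follows that $A_{\alpha+1} = A_\alpha$. If
we had $A_{\beta+1} = A_\beta$ for some $\beta < \alpha$, then the tower would be
constant from stage $\beta$ onwards, giving $A_\beta = R$. Hence
$\tau(A) = \alpha$.
\end{proof}

\section{Idealiser towers} \label{S:ideal}
In this section, we prove Theorem \ref{T:code}. Recall that if
$L \subseteq B(H)$ is a nondegenerate $C^*$-algebra, then $M(L)$ can be identified
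with the {\em idealiser\/}
\[
\{ x \in B(H) \mid xL \subseteq L \text{ and } Lx \subseteq L \}.
\]
The following observation allows us to compute an entire tower on one Hilbert
space.

\begin{Prop} \label{P:ideal}
Let $A \subseteq B(H)$ be a $C^*$-algebra, where $H \neq 0$, and let
$L_1 \supseteq L_2 \supseteq \cdots$ be nondegenerate ideals of $A$. Suppose that
every nonzero ideal of $A$ contains some $L_n$. Then $A$ is prime, and $\Ml(A)$ is
the norm closure of $\bigcup_n M(L_n)$ in $B(H)$.
\end{Prop}

\begin{proof}
Any two nonzero ideals contain a common $L_n \neq 0$. So $A$ is prime, and the
$L_n$ are cofinal among its essential ideals. Since
$L_{n+1} = L_n L_{n+1} = L_{n+1} L_n$, the idealiser of $L_n$ is contained in that
of $L_{n+1}$. This inclusion is the restriction map $M(L_n) \to M(L_{n+1})$.
\end{proof}

Fix hereditary families $( \cS_i \mid i \in I )$. Let $\Lambda$ be an infinite set
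which contains all of the sets $\bigcup \cS_i$, together with an element
$\lambda^*$ lying in none of them. Let $K$ be an ordered field in which every
countable subset is bounded. For example, $K$ can be the ultrapower of
$\mathbb{R}$ by a nonprincipal ultrafilter on $\omega$. Put $\Omega = K^\Lambda$.

\begin{Def} \label{D:box}
A {\em box\/} is a set of the form
\[
b = \{ x \in \Omega \mid p_\lambda \leq x_\lambda < q_\lambda
\text{ for all } \lambda \in s \},
\]
where $s \subseteq \Lambda$ is finite and $p_\lambda < q_\lambda$ are elements of
$K$. We write $s = \supp(b)$, and we call $b$ an {\em $n$-box\/} if $|s| = n$.
\end{Def}

Note that $\Omega$ is the only $0$-box. If two boxes meet, then their intersection
is a box whose support is the union of their supports. The boxes form a base of
clopen sets for a Hausdorff topology on $\Omega$.

Let $G$ be the group of homeomorphisms of $\Omega$ generated by the transpositions
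of two coordinates and the maps which apply an increasing affine transformation of
$K$ to one coordinate. Let $D = I \times G$, with the action $g(i,h) = (i,gh)$. Let
$\Sigma$ be the power set of $D$ with its compact product topology, and let $N$ be
the group of finite subsets of $D$ under $\sd$. Then the group
$\Gamma = N \rtimes G$ acts on the space $Y = \Omega \times \Sigma$ by
\[
(\nu g)(x, \sigma) = (gx, \ \nu \sd g\sigma), \qquad \nu \in N, \ g \in G.
\]
Since $G$ has a metabelian normal subgroup with locally finite quotient and $N$ is
abelian, $\Gamma$ is amenable.

\begin{Lem} \label{L:action}
Let $n \geq 1$.
\begin{enumerate}
\item[(a)] $G$ permutes the $n$-boxes transitively.
\item[(b)] Every countable subset of $\Omega$ is contained in an $n$-box.
\item[(c)] If $T \subseteq \Gamma \smallsetminus \{1\}$ is finite, then every
nonempty open subset of $Y$ contains a nonempty clopen set $V$ such that
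$\gamma V \cap V = \emptyset$ for all $\gamma \in T$.
\end{enumerate}
\end{Lem}

\begin{proof}
Part (a) is clear, and (b) follows from the choice of $K$. By shrinking repeatedly,
it is enough to prove (c) when $T = \{ \nu g \}$. As $Y$ is Hausdorff and has a base
of clopen sets, we need only find a point in each nonempty open set which is moved
by $\nu g$. If $g = 1$, then every point is moved. Otherwise, write
$(gx)_{\pi(\lambda)} = a_\lambda x_\lambda + c_\lambda$, where $\pi$ is a
permutation of $\Lambda$. Choose $\lambda$ such that $\pi(\lambda) \neq \lambda$ or
$(a_\lambda, c_\lambda) \neq (1,0)$. When the other coordinates are fixed, at most
one value of $x_\lambda$ satisfies
$x_{\pi(\lambda)} = a_\lambda x_\lambda + c_\lambda$. So every box contains a point
moved by $g$.
\end{proof}

Let $C = C_b(Y)$ and let $R = C \rtimes_r \Gamma$. We represent $R$ faithfully on
$H = \ell^2(Y \times \Gamma)$ by
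\[
f \delta_{(y,\eta)} = f(y) \delta_{(y,\eta)}, \qquad
u_\gamma \delta_{(y,\eta)} = \delta_{(\gamma y, \gamma \eta)}.
\]
For each box $b$, let $e_b = 1_{b \times \Sigma} \in C$. Then
$u_{\nu g} e_b = e_{gb} u_{\nu g}$. We will use two standard facts about crossed
products; see \cite[Sections 4.1 and 4.2]{bo}.
\begin{enumerate}
\item[(F1)] There is a faithful conditional expectation $E : R \to C$ such that
$E(f u_\gamma) = 0$ for $f \in C$ and $\gamma \neq 1$. The Fourier coefficients
$\widehat{x}(\gamma) = E(x u_\gamma^*)$ of an element $x \in R$ satisfy
$\| \widehat{x}(\gamma) \| \leq \|x\|$ and
$\widehat{fx}(\gamma) = f \widehat{x}(\gamma)$ for $f \in C$. For each
$\varepsilon > 0$, only finitely many of them have norm greater than
$\varepsilon$.
\item[(F2)] Since $\Gamma$ is amenable, every $x \in R$ is a norm limit of finite
sums $\sum_\gamma r_\gamma \widehat{x}(\gamma) u_\gamma$ with
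$r_\gamma \in \mathbb{Q}$. (This is Fej\'{e}r's theorem. One takes
$r_\gamma = |\Phi \cap \gamma \Phi| / |\Phi|$, where $\Phi$ runs through a
F{\o}lner net.)
\end{enumerate}

The next lemma is the reason why our towers never leave $R$. The principle that a
sufficiently long approximate unit leaves little room for multipliers is familiar
from the example $C_0(\omega_1)$. For noncommutative algebras with very few
multipliers, see Ghasemi and Koszmider \cite{gk}.

\begin{Lem} \label{L:rigid}
Let $n \geq 1$ and $x \in B(H)$. If $e_b x \in R$ for every $n$-box $b$, then
$x \in R$.
\end{Lem}

\begin{proof}
Each vector in $H$ has countable support. So Lemma \ref{L:action}(b) implies that
any countably many vectors are fixed by $e_b$ for a single $n$-box $b$. Given
operators $z_k$, we can apply this to the vectors $z_k \xi_{k,j}$, where the
$\xi_{k,j}$ are unit vectors with $\|z_k \xi_{k,j}\| \to \|z_k\|$ as
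$j \to \infty$. This yields the following statement.
\begin{enumerate}
\item[$(*)$] For every countable $Z \subseteq B(H)$, there is an $n$-box $b$ such
that $\|e_b z\| = \|z\|$ for all $z \in Z$.
\end{enumerate}
If $b$ and $c$ are $n$-boxes and $\gamma \in \Gamma$, then
$e_c \, \widehat{e_b x}(\gamma) = e_b \, \widehat{e_c x}(\gamma)$. As the $n$-boxes
form an open cover of $\Omega$, there is a function $f_\gamma \in C$, of norm at
most $\|x\|$, such that
\[
e_b f_\gamma = \widehat{e_b x}(\gamma) \qquad \text{for every $n$-box } b.
\]
Suppose that infinitely many of the $f_\gamma$ have norm greater than some
$\varepsilon > 0$. By $(*)$, there is an $n$-box $b$ for which infinitely many
Fourier coefficients of $e_b x$ have norm greater than $\varepsilon$, contrary to
(F1). Hence only countably many of the $f_\gamma$ are nonzero.

It follows that the set $\mathcal{F} \subseteq R$ of all finite sums
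$\sum_\gamma r_\gamma f_\gamma u_\gamma$ with $r_\gamma \in \mathbb{Q}$ is
countable. By $(*)$, there is an $n$-box $b$ such that
\[
\| x - y \| = \| e_b x - e_b y \| \qquad \text{for all } y \in \mathcal{F}.
\]
Applying (F2) to $e_b x$, we see that the right-hand side can be made arbitrarily
small. Thus $x \in R$.
\end{proof}

We now define the subalgebras of $R$ which will occur in the tower. They contain
$C$ and the unitaries $u_g$ for $g \in G$, but only restrictions of the unitaries
$u_\nu$ for $\nu \in N$. This is a construction of the kind used for partial
crossed products \cite{ex}.

\begin{Def} \label{D:algebra}
An ideal $O$ of $C$ is {\em large\/} if it is $N$-invariant and every box contains a
box $b$ with $e_b \in O$. Let $\bO = ( O_i \mid i \in I )$ be a family of large
ideals. For $d = (i,g) \in D$ and $\nu \in N$, put
\[
O_d = g O_i \qquad \text{and} \qquad O_\nu = \bigcap_{d \in \nu} O_d ,
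\]
where $O_\emptyset = C$. Then $A(\bO)$ denotes the closed linear span of
\[
\{ f u_{\nu g} \mid \nu \in N, \ g \in G, \ f \in O_\nu \}.
\]
\end{Def}

Translates and finite intersections of large ideals are large. So each $O_\nu$ is
large, and $g O_\nu = O_{g\nu}$.

\begin{Lem} \label{L:algebra}
\begin{enumerate}
\item[(a)] $A(\bO)$ is a unital $C^*$-subalgebra of $R$. An element $x \in R$
belongs to $A(\bO)$ if and only if $\widehat{x}(\nu g) \in O_\nu$ for all
$\nu \in N$ and $g \in G$.
\item[(b)] Let $( \bO^j )_j$ be a nonempty chain of families of large ideals,
increasing in each coordinate, and let $O_i$ be the closure of $\bigcup_j O^j_i$.
Then $A(\bO)$ is the closure of $\bigcup_j A(\bO^j)$.
\end{enumerate}
\end{Lem}

\begin{proof}
(a) Let $f \in O_\nu$ and $f' \in O_{\nu'}$. Then
\[
(f u_{\nu g})(f' u_{\nu' g'})
= f \cdot (\nu g)(f') \, u_{(\nu \sd g\nu') g g'},
\]
and the coefficient lies in $O_\nu \cap O_{g\nu'} \subseteq O_{\nu \sd g\nu'}$.
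Similarly, $(f u_{\nu g})^*$ is the product of an element of $O_{g^{-1}\nu}$ with
$u_{(g^{-1}\nu) g^{-1}}$. So $A(\bO)$ is a $C^*$-algebra, and it contains $C$. The
condition on Fourier coefficients is necessary by continuity and sufficient by
(F2).

(b) The intersection of finitely many ideals of $C$ is the closed span of their
product. Hence $O_\nu$ is the closure of $\bigcup_j O^j_\nu$ for each
$\nu \in N$.
\end{proof}

For the next two lemmas, fix $\bO$ and write $A = A(\bO)$. For $n \geq 1$, let
$L_n$ be the ideal of $A$ generated by the projections $e_b$, where $b$ is an
$n$-box. These ideals are nondegenerate, since the $n$-boxes cover $\Omega$. They
decrease, since every $(n+1)$-box is contained in an $n$-box. The first half of the
following proof is the usual argument for topologically free actions; compare
Archbold and Spielberg \cite{as}.

\begin{Lem} \label{L:cofinal}
Every nonzero ideal $L$ of $A$ contains some $L_n$.
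\end{Lem}

\begin{proof}
As $E$ is faithful, there is a positive $a \in L$ with $\|E(a)\| = 1$. Choose a
finite sum $a_0 = \sum_{\gamma \in T} f_\gamma u_\gamma$ such that
$\|a - a_0\| < 1/4$. By Lemma \ref{L:action}(c), there is a nonempty clopen set $V$
on which $E(a) > 3/4$ and such that $\gamma V \cap V = \emptyset$ for all
$\gamma \in T \smallsetminus \{1\}$. Then $1_V a_0 1_V = 1_V E(a_0)$, and so
\[
\| 1_V a 1_V - 1_V E(a) \| < 1/2 .
\]
Thus $1_V a 1_V \geq \frac{1}{4} 1_V$, which implies that $1_V \in L$.

The set $V$ contains a set $b \times W$, where $b$ is an $n$-box for some
$n \geq 1$ and $W = \{ \sigma \in \Sigma \mid \sigma \cap \nu_0 = \nu_1 \}$ for some
finite sets $\nu_1 \subseteq \nu_0$. Since $O_{\nu_0}$ is large, we can shrink $b$,
increasing $n$ if necessary, so that $e_b \in O_{\nu_0}$. For each
$\nu \subseteq \nu_0$, we now have $e_b u_\nu \in A$, and hence
\[
1_{b \times \nu W} = (e_b u_\nu) \, 1_{b \times W} \, (e_b u_\nu)^* \in L .
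\]
The sets $\nu W$ for $\nu \subseteq \nu_0$ partition $\Sigma$. Therefore
$e_b \in L$. Since $u_g \in A$ for all $g \in G$, Lemma \ref{L:action}(a) gives
$L_n \subseteq L$.
\end{proof}

\begin{Def} \label{D:ideal}
If $O$ is a large ideal and $n \geq 1$, let
\[
(O : n) = \{ f \in C \mid e_b f \in O \text{ for every $n$-box } b \}.
\]
These are large ideals which contain $O$ and increase with $n$. Let $O'$ be the
closure of their union. We set $O^{(0)} = O$ and
$O^{(\beta+1)} = (O^{(\beta)})'$, and at limit ordinals we take the closure of the
union. These operations are applied to families $\bO$ coordinatewise.
\end{Def}

The operation $O \mapsto (O:n)$ commutes with translation by $G$ and with finite
intersections. So the ideal which Definition \ref{D:algebra} associates with
$(\bO : n)$ and $\nu$ is $(O_\nu : n)$.

\begin{Lem} \label{L:mult}
$M(L_n) = A((\bO : n))$.
\end{Lem}

\begin{proof}
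In this proof, $b$ ranges over the $n$-boxes. From the identity
$f u_{\nu g} e_b = e_{gb} f u_{\nu g}$, we see that $L_n$ is both the closed span of
the sets $e_b A$ and the closed span of the sets $A e_b$. Consequently
\[
M(L_n) = \{ x \in B(H) \mid e_b x \in A \text{ and } x e_b \in A
\text{ for all } b \}.
\]
If $f \in (O_\nu : n)$, then $e_b f u_{\nu g}$ and
$f u_{\nu g} e_b = e_{gb} f u_{\nu g}$ both lie in $A$. This shows that
$A((\bO : n)) \subseteq M(L_n)$.

Conversely, let $x \in M(L_n)$. By Lemma \ref{L:rigid}, we have $x \in R$. Moreover,
\[
e_b \, \widehat{x}(\nu g) = \widehat{e_b x}(\nu g) \in O_\nu
\]
for every $b$, and so $\widehat{x}(\nu g) \in (O_\nu : n)$. Now apply Lemma
\ref{L:algebra}(a).
\end{proof}

We have arrived at the counterpart of \cite[Lemma 2.4]{ht}.

\begin{Prop} \label{P:tower}
Let $\bO$ be a family of large ideals. Then $A(\bO)$ is prime, and for every ordinal
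$\beta$,
\[
A(\bO)_\beta = A(\bO^{(\beta)}).
\]
The embeddings in the tower are the inclusions between these subalgebras of $R$.
\end{Prop}

\begin{proof}
By Lemma \ref{L:cofinal}, Proposition \ref{P:ideal} applies to $A(\bO)$. So
$A(\bO)$ is prime, and Lemmas \ref{L:mult} and \ref{L:algebra}(b) give
$\Ml(A(\bO)) = A(\bO')$. Since this holds for every family of large ideals, the
result follows by induction on $\beta$. At limit stages, we use Lemma
\ref{L:algebra}(b) again.
\end{proof}

It remains to choose the ideals. For $i \in I$, let $O_i$ be the ideal of $C$
generated by
\[
\{ e_b \mid \supp(b) \notin \cS_i \}.
\]
This ideal is $N$-invariant, since its generators are fixed by $N$. It is large,
since every box contains a box whose support includes $\lambda^*$.

\begin{Lem} \label{L:boxes}
Let $i \in I$. For every box $b$ and every ordinal $\beta$,
\[
e_b \in O_i^{(\beta)} \quad \text{if and only if} \quad
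\supp(b) \notin \cS_i^{(\beta)}.
\]
\end{Lem}

\begin{proof}
If $e_b$ lies in the closure of a directed union of ideals of $C$, then it lies in
one of them. Indeed, if $\|e_b - f\| < 1$, then $f$ is bounded away from zero on the
clopen set $b \times \Sigma$, and so $e_b \in Cf$. We argue by induction on $\beta$,
and this remark takes care of limit ordinals. Let $s = \supp(b)$.

Suppose that $\beta = 0$. If $s \notin \cS_i$, then $e_b \in O_i$ by definition.
Conversely, suppose that $e_b \in O_i$. By the remark, $b$ is covered by finitely
many boxes $c_1, \dots, c_m$ whose supports are not in $\cS_i$. If
$s \in \cS_i$, then as $\cS_i$ is hereditary, we can pick
$\lambda_j \in \supp(c_j) \smallsetminus s$ for each $j$. But a point of $b$ whose
coordinates $x_{\lambda_1}, \dots, x_{\lambda_m}$ are sufficiently large lies in
none of the $c_j$. Hence $s \notin \cS_i$.

Now assume the result for $\beta$. By the remark, $e_b \in O_i^{(\beta+1)}$ if and
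only if there is an $n \geq 1$ such that $e_b e_c \in O_i^{(\beta)}$ for every
$n$-box $c$. Every $t \subseteq \Lambda$ of size $n$ is the support of a box which
meets $b$. So, by the inductive hypothesis, the last condition says that
$s \cup t \notin \cS_i^{(\beta)}$ whenever $|t| = n$. Since $\cS_i^{(\beta)}$ is
hereditary, this means that $s$ has no superset of size at least $n$ in
$\cS_i^{(\beta)}$. Such an $n$ exists exactly when
$s \notin \cS_i^{(\beta+1)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:code}]
Let $A = A(\bO)$ for the family $\bO$ which we have just chosen. Proposition
\ref{P:tower} shows that $A$ is prime and that (b) holds. Applying the same
proposition to the family all of whose ideals are $C$, we obtain (a).

By Lemma \ref{L:algebra}(a), we have $A(\bO^{(\beta)}) = R$ if and only if
$1 \in O_i^{(\beta)}$ for all $i \in I$. (For the forward implication, consider
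$u_\nu$ with $\nu = \{ (i,1) \}$.) Now $1 = e_\Omega$ and
$\supp(\Omega) = \emptyset$. So by Lemma \ref{L:boxes}, we have
$1 \in O_i^{(\beta)}$ if and only if $\emptyset \notin \cS_i^{(\beta)}$, that is, if
and only if $\cS_i^{(\beta)} = \emptyset$. This proves (c).
\end{proof}

\section{Outer derivations} \label{S:der}
In this section, we prove Theorem \ref{T:der}. Once again, there will be a cofinal
sequence of ideals $L_n$, and the algebra will be assembled from separate
components. The $n^{th}$ component is a chain of planks, glued edge to edge as in
the classical Tychonoff corkscrew. Our derivation will be implemented by an
operator $h$ which climbs from $0$ to $1$ along this chain in steps of size
$2^{-n}$, whereas a multiplier of $L_n$ cannot climb at all. The partial isometries
which connect the components are modelled on the generators of a graph
$C^*$-algebra.

Let $F = \omega_1 \times \{0,1\}$. We call the elements of $F$ {\em letters}, and we
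write $|e| = j$ if $e = (\eta, j)$. For $n \geq 1$, let $P_n$ be the set of sequences
$(p_k \mid k \geq n)$ of letters such that $p_k = (0,0)$ for all but finitely many
$k$. We write elements of $P_n$ in the form $(e,p)$, where $e \in F$ and
$p \in P_{n+1}$. A sequence all of whose terms are $(0,0)$ will be denoted by $o$.
Let
\[
Z_n = \{ 0, 1, \dots, 2^n \} \times \omega_1 \times \omega_1 \times P_{n+1},
\]
and let $X$ be the disjoint union of all of the sets $P_n$ and $Z_n$. We regard an
injection between subsets of $X$ as a partial isometry of $\ell^2(X)$.

\begin{Def} \label{D:gen}
For $n \geq 1$, $e \in F$, $1 \leq i \leq 2^n$ and $\xi < \omega_1$, define
$t_{n,e} : P_{n+1} \to P_n$ and $s_{n,i,\xi} : P_n \to Z_n$ by
\begin{align*}
t_{n,e}(p) &= (e,p), \\
s_{n,i,\xi}((\eta,0),p) &= (i-1, \eta, \xi, p), \\
s_{n,i,\xi}((\eta,1),p) &= (i, \xi, \eta, p).
\end{align*}
Let $A \subseteq B(\ell^2(X))$ be the $C^*$-algebra which they generate. Let
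$q_n = s_{n,i,\xi}^* s_{n,i,\xi}$ be the projection onto $\ell^2(P_n)$, and let $L_n$
be the ideal of $A$ generated by $q_n$.
\end{Def}

The algebra $A$ has $\aleph_1$ generators and contains the uncountably many
orthogonal projections $t_{1,e} t_{1,e}^*$. So its density character is $\aleph_1$.
Since $q_{n+1} = t_{n,e}^* q_n t_{n,e}$, the ideals $L_n$ decrease.

\begin{Lem} \label{L:irred}
$A$ acts irreducibly on $\ell^2(X)$, and every nonzero ideal of $A$ contains some
$L_n$.
\end{Lem}

\begin{proof}
For $m \geq 1$, let $X_m = P_m \cup \bigcup_{n<m} (P_n \cup Z_n)$. Each point of
$X_m$ ends in a sequence belonging to $P_m$. Splitting off this tail, we can write
$X_m = W_m \times P_m$. For $w \in W_m$, let
\[
v_w : P_m \to \{w\} \times P_m
\]
be the natural bijection. Since $Z_n$ is covered by the ranges of the maps
$s_{n,i,\xi}$, each $v_w$ is either $q_m$ or a product of generators. Thus
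$v_w \in A$.

For each $x \in X$, the projections $v_w v_w^*$ whose ranges contain $\delta_x$
decrease, as $m \to \infty$, to the projection onto $\mathbb{C} \delta_x$. So every
operator which commutes with $A$ is diagonal. If $x, x' \in X$, then for large $m$
both points lie in $X_m$ and have tail $o$, and hence
$v_{w'} v_w^* \delta_x = \delta_{x'}$ for suitable $w, w' \in W_m$. It follows that
the commutant of $A$ consists of scalars.

Let $B_m$ be the $C^*$-algebra generated by those generators whose index $n$ is less
than $m$. Every element of $B_m$ has the form $z \otimes 1$ on
$\ell^2(X_m) = \ell^2(W_m) \otimes \ell^2(P_m)$ and vanishes on the orthogonal
complement, since this is true of the generators. The algebras $B_m$ increase and
have dense union in $A$. So a nonzero ideal $L$ of $A$ contains a nonzero element $a$
of some $B_m$. For suitable $w, w' \in W_m$, the operator $v_w^* a v_{w'}$ is a
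nonzero multiple of $q_m$. Hence $L_m \subseteq L$.
\end{proof}

In particular, $A$ is primitive and its nonzero ideals are nondegenerate. By
Proposition \ref{P:ideal}, $\Ml(A)$ is the closure of $\bigcup_n M(L_n)$ in
$B(\ell^2(X))$.

Let $h$ be the operator of multiplication by the bounded real function given by
\begin{align*}
h(p) &= \sum_{k \geq n} 2^{-k} |p_k| && \text{on } P_n, \\
h(i,\xi,\eta,p) &= 2^{-n} i + h(p) && \text{on } Z_n .
\end{align*}
A direct calculation gives
\[
[h, t_{n,e}] = 2^{-n} |e| \, t_{n,e} \qquad \text{and} \qquad
[h, s_{n,i,\xi}] = 2^{-n} (i-1) \, s_{n,i,\xi} .
\]
As $h$ is self-adjoint, the adjoints of the generators are also eigenvectors for
$[h, \cdot \,]$. Therefore $a \mapsto [h,a]$ is a derivation of $A$.

In the rest of this section, the limit of a function on $F$ or on $\omega_1$ is taken
along the cofinite filter. If such a limit exists, then the function is equal to its
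limit outside a countable set.

\begin{Lem} \label{L:limit}
If $a \in A$ and $n \geq 1$, then the function
\[
e \longmapsto \langle a \delta_{(e,o)}, \delta_{(e,o)} \rangle ,
\qquad (e,o) \in P_n ,
\]
has a limit on $F$.
\end{Lem}

\begin{proof}
The set of $a$ with this property is closed. So we can suppose that $a$ is a
$*$-polynomial in finitely many generators. Choose a finite set
$\Theta \subseteq \omega_1$ such that these generators have the form $t_{k,e}$ with
$e \in \Theta \times \{0,1\}$, or $s_{k,i,\xi}$ with $\xi \in \Theta$. Let $\pi$ be
any permutation of $F$ which fixes $\Theta \times \{0,1\}$ pointwise. We define a
permutation $\widetilde{\pi}$ of $X$ as follows.
\begin{enumerate}
\item[(i)] On $P_k$ for $k \leq n$, and on $Z_k$ for $k < n$, it applies $\pi$ to the
letter in position $n$.
\item[(ii)] If $1 \leq i \leq 2^n$, $\xi \in \Theta$ and
$e \notin \Theta \times \{0,1\}$, then it sends $s_{n,i,\xi}(e,p)$ to
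$s_{n,i,\xi}(\pi e, p)$.
\item[(iii)] It fixes all other points.
\end{enumerate}
In (ii), exactly one of the two $\omega_1$-coordinates of $s_{n,i,\xi}(e,p)$ belongs
to $\Theta$. Hence this point determines $i$, $\xi$, $e$ and $p$, and so
$\widetilde{\pi}$ is well defined.

The unitary $\widetilde{\pi}$ commutes with each generator occurring in $a$. For
generators of index $k < n$, this holds because they do not affect the letter in
position $n$. For those of index $k > n$, and for the relevant $t_{n,e}$, it holds
because their domains and ranges are fixed pointwise. For the relevant
$s_{n,i,\xi}$, it follows from (ii) and (iii). Thus $\widetilde{\pi}$ commutes with
$a$. Since $\pi$ was arbitrary, our function is constant outside the finite set
$\Theta \times \{0,1\}$.
\end{proof}

\begin{Lem} \label{L:far}
If $n \geq 1$ and $y \in M(L_n)$, then $\| y - h \| \geq 1/2$.
\end{Lem}

\begin{proof}
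Let $r = \|y - h\|$. For $x = (i,\xi,\eta,o) \in Z_n$, put
$f(i,\xi,\eta) = \langle y \delta_x, \delta_x \rangle$. Then
\begin{equation} \label{E:near}
| f(i,\xi,\eta) - 2^{-n} i | \leq r .
\end{equation}
Let $1 \leq i \leq 2^n$ and $\xi < \omega_1$. Since
$s_{n,i,\xi} = s_{n,i,\xi} q_n \in L_n$, we have
$s_{n,i,\xi}^* \, y \, s_{n,i,\xi} \in A$. Applying Lemma \ref{L:limit} to this
element, we obtain a number $c(i,\xi)$ such that
\begin{equation} \label{E:limits}
c(i,\xi) = \lim_\eta f(i-1,\eta,\xi) = \lim_\eta f(i,\xi,\eta).
\end{equation}
As $c$ is bounded, there is a sequence of distinct ordinals along which
$c(1, \cdot \,)$ converges, say to $z$. We claim that for every
$1 \leq i \leq 2^n$, there are distinct ordinals $\xi_k$, $k < \omega$, such that
$c(i,\xi_k) \to z$.

Suppose that we have such ordinals for some $i < 2^n$. By the second limit in
(\ref{E:limits}), all but countably many $\eta < \omega_1$ satisfy
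\[
f(i,\xi_k,\eta) = c(i,\xi_k) \qquad \text{for every } k < \omega .
\]
For each such $\eta$, the first limit in (\ref{E:limits}) gives
\[
c(i+1,\eta) = \lim_{k \to \infty} f(i,\xi_k,\eta) = z .
\]
There are infinitely many such $\eta$, and so the claim follows by induction.

By (\ref{E:near}) and (\ref{E:limits}), we have $|c(1,\xi)| \leq r$ and
$|c(2^n,\xi) - 1| \leq r$ for all $\xi$. Hence $|z| \leq r$ and $|z - 1| \leq r$,
which implies that $r \geq 1/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:der}]
By Lemma \ref{L:far}, we have $h \notin \Ml(A)$. Suppose that some $y \in \Ml(A)$
satisfies $[y,a] = [h,a]$ for all $a \in A$. Then $h - y$ commutes with $A$, and so it
is a scalar by Lemma \ref{L:irred}. Since $\Ml(A)$ contains the identity operator,
this gives $h \in \Ml(A)$, a contradiction. Thus (a) holds.

Every element of $L_n$ is a product of two elements of $L_n$, and hence
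$[h, L_n] \subseteq L_n$. If $y \in M(L_n)$ and $a \in L_n$, then
\[
[h,y] a = [h, ya] - y [h,a] \in L_n ,
\]
and likewise $a [h,y] \in L_n$. So $[h, M(L_n)] \subseteq M(L_n)$ for each $n$. It
follows that $y \mapsto [h,y]$ is a derivation of $\Ml(A)$. By the previous
paragraph, this derivation is outer, which proves (b).
\end{proof}

\end{document}
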